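# Random Riemann surfaces have no filling of small renormalized volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** A conjecture attributed to Maldacena says that every closed Riemann surface of genus at least 2 bounds a hyperbolic handlebody of negative renormalized volume. We disprove it in every sufficiently large genus. For a Weil–Petersson random surface of genus $g$, every convex co-compact filling has renormalized volume at least $(3.66\ldots-o(1))g$, with probability tending to 1. We deduce that handlebodies need not minimize renormalized volume, and that every Schottky uniformization of such a random surface has a limit set of dimension greater than 1.

## 1. Introduction

A *filling* of a closed Riemann surface $X$ is an oriented convex co-compact hyperbolic 3-manifold $M$, without closed components, whose conformal boundary is $X$. It is a *Schottky filling* if its components are handlebodies. The renormalized volume $V_R(M)$ is normalized to vanish on Fuchsian manifolds.

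**Conjecture** (Maldacena; see [VP] and [CGS, §1.1]). Every connected $X$ of genus $g\ge2$ has a Schottky filling with $V_R<0$.

A related expectation is that the filling of least renormalized volume is a handlebody [MRW, §2.3], [Sch].

**Previous results.** Vargas Pallete [VP] proved the conjecture for surfaces with $g-1$ suitable curves of small extremal length. Cremaschi, Giovannini and Schlenker [CGS] proved it for surfaces with sufficiently short geodesics. Brock and Vargas Pallete [BV] showed that classical Schottky groups have $V_R<(6g-8)\pi$, and $V_R<-2\pi$ if the defining planes are at distance at least 4. Numerical evidence in genus 2 is given in [MRW].

In the other direction, $V_R\ge0$ when the boundary is incompressible [BBB]. The lower bounds for compressible boundary [BC, BBB] do not determine the sign. To my knowledge, no counterexample to either statement was known.

Let $v_8=3.6638\ldots$ be the volume of the regular ideal octahedron.

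**Theorem A.** Fix $\varepsilon>0$. With Weil–Petersson probability tending to 1 as $g\to\infty$, every filling $M$ of $X\in\mathcal M_g$ satisfies
$$V_R(M)>(v_8-\varepsilon)g .$$

**Theorem B.** Fix $\varepsilon>0$. For all large $g$, some connected surface of genus $g$ has a filling $N$ such that $V_R(N)\le V_R(M)-(v_8-\varepsilon)g$ for every Schottky filling $M$ of the same surface.

**Theorem C.** If $M$ is a connected convex co-compact hyperbolic 3-manifold with $V_R(M)>0$, then its limit set has Hausdorff dimension greater than 1.

By Theorems A and C, most surfaces of large genus have no Schottky uniformization of dimension at most 1. This contradicts Theorem 1.1 of the preprint [Hou], which asserts that a uniformization of dimension less than 1 always exists. We do not decide whether every surface has a classical Schottky uniformization. Our genus threshold is not effective, and we do not claim that $v_8$ is optimal.

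**Method.** We start from the idea of Bridgeman and Bromberg [BB] that the Osgood–Stowe differential controls both the Epstein foliation and the variation of W-volume. Running the foliation inward to its cut locus expresses $V_R$ as an integral over $X$. We then deform a filling of small volume until the differential is small on average. The integral formula forces a definite fraction of the filling to look Fuchsian. This gives the surface a partial mirror symmetry, and such surfaces are rare.

The deformation step follows the idea of the gradient flow in [BBB]. The constant $v_8$ comes from a stationary version of Miyamoto's inequality [Mi], which we prove. The counting strategy is in the spirit of Guth, Parlier and Young [GPY].

The letter $C$ denotes absolute constants, and $A=2\pi|\chi(X)|$ is the hyperbolic area.

## 2. An integral formula for $V_R$

### Epstein surfaces and W-volume

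Let $\Lambda\subset\hat{\mathbb C}$ be compact with at least three points. Let $\rho|dz|$ be the hyperbolic metric on each component of $\Omega=\hat{\mathbb C}\setminus\Lambda$. Its Osgood–Stowe differential is $Q=(\log\rho)_{zz}-(\log\rho)_z^2$. The function $k=2|Q|/\rho^2$ is the pointwise norm of the Schwarzian of the uniformizing map.

For $x\in\mathbb H^3$, let $\nu_x$ be the visual metric and put $b_x=\log(\rho/\nu_x)$. For fixed $z$, the function $x\mapsto b_x(z)$ is a Busemann function. The *Epstein point* $E_t(z)$ is the unique $x$ with $b_x(z)=t$ and $db_x(z)=0$.

We use the following facts from [BB], which builds on work of Epstein and of Krasnov–Schlenker [KS]. Our parameter $t$ increases inward.

**(E1)** The curve $t\mapsto E_t(z)$ is a unit speed geodesic issuing from $z$ and normal to the surfaces $E_t$. The area element of $E_t$ is $|J|\,dA$, where
$$J(t,z)=\cosh^2t-e^{2t}k(z)^2 .$$

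**(E2)** Let $M=\mathbb H^3/\Gamma$ be a filling of $X=\Omega/\Gamma$. For large $S$, the surface $E_{-S}$ bounds a compact convex set $N_S\subset M$, and
$$V_R(M)=\operatorname{vol}N_S-\tfrac12\int_{\partial N_S}H\,da-\tfrac12AS ,$$
where $H$ is the mean curvature. The same construction defines $W(M,h)$ for any smooth conformal metric $h$ on $X$.

**(E3)** If $h_1=e^{2u}h_0$, then
$$W(M,h_1)-W(M,h_0)=-\tfrac14\int u\,(K_0\,dA_0+K_1\,dA_1).$$
In particular, this difference is independent of $M$.

**(E4)** Vary $h$ arbitrarily, and deform $M$ accordingly by the Ahlfors–Bers theorem. Then
$$\delta W=\tfrac14\int\delta K\,dA_h-2\operatorname{Re}\int Q(h)\mu .$$
Here $Q(h)$ is the Osgood–Stowe differential of $h$ and $\mu$ is the infinitesimal Beltrami differential. In particular, the Teichmüller norm of $dV_R$ is a fixed multiple of $\int_Xk\,dA$.

### The cut time

Since $b_x\to+\infty$ at $\Lambda$, the function $m(x)=\min_\Omega b_x$ is well defined, and it is 1-Lipschitz. Define the *cut time*
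$$\tau(z)=\sup\{t: m(E_t(z))=t\}.$$

By a Möbius map, unique up to rotation, we can *normalize at $z$* so that $z=0$, $\rho(0)=2$ and $d\rho(0)=0$. Then $E_t(0)=(0,e^t)$ in the upper half-space, and
$$b_{E_t(0)}(\zeta)=t+\log\Big(\tfrac12\rho(\zeta)\big(1+e^{-2t}|\zeta|^2\big)\Big).$$
Hence
$$e^{-2\tau(0)}=\max\Big(0,\ \sup_{\zeta\in\Omega\setminus\{0\}}\frac{2/\rho(\zeta)-1}{|\zeta|^2}\Big).\tag{1}$$

For $t<\tau(0)$, the point $0$ is the unique minimizer of $b_{E_t(0)}$. The quadratic part of this function at $0$ is $(1+e^{-2t})|\zeta|^2+\operatorname{Re}(Q\zeta^2)$, with $|Q|=2k$. It is nonnegative at a minimum, so
$$J(t,z)\ge0\qquad\text{for }t\le\tau(z).\tag{2}$$

Let $\mathcal K_c$ be the space of sets $\Lambda\subset\{|\zeta|\ge c\}$ that are normalized at $0$, with the Hausdorff topology.

**Lemma 1.** The space $\mathcal K_c$ is compact. The quantities $k(0)$ and $\tau(0)\in(-\infty,+\infty]$ are continuous on it.

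*Proof.* Let $\Lambda_n\to\Lambda$ with $\Lambda_n\in\mathcal K_c$. If $\Lambda$ had at most two points, the Schwarz lemma would give $\rho_n(0)\to0$. So $\Lambda$ has at least three points. By the kernel theorem for covering maps [He], the uniformizing maps converge, and $\rho_n\to\rho$ smoothly on compact subsets of $\Omega$. Thus $\Lambda\in\mathcal K_c$ and $k_n(0)\to k(0)$.

Put $o=(0,1)$ and extend $\nu_o/\rho_n$ by zero on $\Lambda_n$. Comparison with thrice-punctured spheres shows that these functions are uniformly small near $\Lambda$ for large $n$. Hence they converge uniformly on the sphere. The quotients in (1) therefore converge uniformly away from $0$. Near $0$ they converge uniformly by Taylor's formula. ∎

Put $v(t)=\int_0^t\cosh^2s\,ds=t/2+\sinh(2t)/4$.

**Proposition 2.** For every filling $M$ of $X$,
$$V_R(M)=\int_XG\,dA,\qquad G=v(\tau)-\tfrac12e^{2\tau}k^2 .$$
If the injectivity radius of $\Omega$ at $z$ is at least $\delta/2$, then $G(z)\ge-D(\delta)$, where $D$ depends only on $\delta$.

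*Proof.* Normalize at such a point $z$. The uniformizing map is univalent on a hyperbolic disc of radius $\delta/2$. By the area theorem, $\Lambda\in\mathcal K_c$ for some $c=c(\delta)$. Lemma 1 then bounds $k(z)$ from above and $\tau(z)$ from below.

The function $\Phi(t)=v(t)-\frac12e^{2t}k^2$ has derivative $J$, so by (2) it is nondecreasing up to $\tau$. This gives the lower bound on $G=\Phi(\tau)$.

Every $x$ equals $E_{m(x)}(z)$, where $z$ is a minimizer of $b_x$. So $(z,t)\mapsto E_t(z)$ maps $\{t\le\tau\}$ onto $\mathbb H^3$, and it is injective on $\{t<\tau\}$. For large $S$, the complement of $N_S$ is the union of the outward normal rays, which is $\{m<-S\}$. In particular, $m$ and $\tau$ are bounded above. The graph of $\tau$ has measure zero, so
$$\int_MF(m)\,d\mathrm{vol}=\int_X\int_{-\infty}^{\tau}F(t)J\,dt\,dA\tag{3}$$
for every nonnegative Borel function $F$.

It follows that $\operatorname{vol}N_S=\int_X(\Phi(\tau)-\Phi(-S))\,dA$. Also
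$$\tfrac12\int_{\partial N_S} H\,da=\tfrac14\frac d{dS}\int_XJ(-S,z)\,dA=\int_X\big(-\Phi(-S)-S/2\big)\,dA .$$
Substituting into (E2) proves the formula. ∎

## 3. Nets, sparse surfaces and descent

A *net* in a closed hyperbolic surface $Y$ is a 1-separated, 2-dense subset. The Delaunay cellulation of its lift to $\mathbb H^2$ descends to $Y$. Its faces are convex polygons inscribed in circles of radius at most 2, with no net points inside the circles.

**Lemma 3.** Suppose two surfaces of systole at least $\delta$ have nets with isomorphic Delaunay cellulations. Then, up to reversing orientation, their Teichmüller distance in moduli space is bounded in terms of $\delta$ alone.

*Proof.* Edges have length at most 4. The faces meeting a segment of length $L$ in $\mathbb H^2$ have $O_\delta(L+1)$ vertices in total. So each lifted 1-skeleton is quasi-isometric to $\mathbb H^2$, with constants depending only on $\delta$. The isomorphism therefore gives an equivariant, uniformly quasisymmetric map of the circle. Its Douady–Earle extension [DE] is equivariant and uniformly quasiconformal. ∎

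Fix a nonincreasing function $D(\delta)\ge\delta^{-2}$ on $(0,1]$ that serves as the bound in both Proposition 2 and Lemma 3.

Let $\delta_Y=\min(1,\operatorname{sys}Y)$, and let $n_Y(L)$ be the number of primitive closed geodesics of length at most $L$. Call a sequence $Y_n$ of genera $g_n\to\infty$ *sparse* if
$$D(\delta_{Y_n})\,n_{Y_n}(L)=o(g_n)\qquad\text{for every }L.$$

A translation of length $\ell$ moves a point at distance $d$ from its axis by less than $2r$ only if $\sinh(\ell/2)\cosh d<\sinh r$. Modulo the translation, this region has area at most $4\sinh r$. Thus
$$\operatorname{area}\{\operatorname{inj}_Y<r\}\le4\sinh r\cdot n_Y(2r).\tag{4}$$
By Proposition 2, all fillings $M_n$ of a sparse sequence therefore satisfy
$$V_R(M_n)\ge\int_{Y_n}\max(G,-D(1))\,dA-o(A_n).\tag{5}$$

**Lemma 4.** Let $M$ be a filling of $X$ with $V_R(M)\le A$. Write $M_Y$ for its deformation with boundary $Y$. Suppose $V_R(M_Y)\ge-C_0A$ on the closed Teichmüller ball of radius $T$ about $X$. Then some $Y$ in this ball satisfies
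$$V_R(M_Y)\le V_R(M),\qquad\int_Yk\,dA\le C(C_0+2)A/T .$$

*Proof.* Minimize $V_R(M_Y)+(C_0+2)A\,d(X,Y)/T$ over the compact ball. On the boundary this function is at least $2A$, so the minimum is interior. At the minimum, $\|dV_R\|\le(C_0+2)A/T$. Apply (E4). ∎

## 4. Fillings of small volume are partly Fuchsian

Put $\kappa=v_8/4\pi$, and let $\mathbb D$ be the unit disc. We will need the identity
$$\kappa=\frac3\pi\int_0^{\pi/6}\operatorname{artanh}\frac1{2\cos\varphi}\,d\varphi .\tag{6}$$
The integrand equals $\frac12\log\big(\tan\frac{3\varphi}2/\tan\frac\varphi2\big)$. So (6) follows from the classical values $\int_0^{\pi/4}\log\tan=-v_8/4$ and $\int_0^{\pi/12}\log\tan=-v_8/6$. (The number $v_8/4$ is Catalan's constant.)

**Lemma 5.** Let $\Lambda$ be a random compact set whose law is invariant under $\operatorname{Aut}\mathbb D$. Suppose that almost surely $\Lambda\ne\partial\mathbb D$, all components of $\Omega$ are round discs, and one of them is $\mathbb D$. Then $\mathbb E\,v(\tau(0))\ge\kappa$.

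*Proof.* **Step 1: the cut time.** Work in the hyperboloid model. The discs bound disjoint half-spaces $\{\langle x,n_j\rangle>0\}$, where the $n_j$ are unit vectors and $n_0$ corresponds to $\mathbb D$. Identify $\mathbb D$ with the plane $\Pi=n_0^\perp\cap\mathbb H^3$. For $j\neq0$, write $\langle n_0,n_j\rangle=-\cosh\ell_j$.

The minimum of $b_x$ over a disc is the signed distance from $x$ to its half-space. For $y\in\Pi$ we have $E_t(y)=y\cosh t-n_0\sinh t$. This point is at signed distance at least $t$ from the $j$-th half-space exactly when
$$\tanh t\le w_j(y):=-\frac{\langle y,n_j\rangle}{1+\cosh\ell_j}.$$
Hence $w:=\tanh\tau=\min(1,\inf_{j\ne0}w_j)$.

The projection of $n_j$ to $n_0^\perp$ is timelike or null. It is nonzero because $\Lambda\neq\partial\mathbb D$. Therefore
$$w_j>0,\qquad\operatorname{Hess}w_j=w_j\,g_\Pi,\qquad|\nabla w_j|\le w_j .$$

Only boundedly many disjoint half-spaces can meet a ball of given radius. So on each unit ball in $\Pi$, only boundedly many $w_j$ take a value at most $3/4$. The set $\{w\le3/4\}$ is thus divided into convex cells $\{w=w_j\}$ with bounded local complexity. We call a common side of two cells an *edge*.

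Seen from distance $t$, a half-space is a spherical cap of angular radius $\alpha$, where $\cos\alpha=\tanh t$. Suppose $r$ such caps are disjoint. Summing their centres as unit vectors gives $1+(r-1)\cos2\alpha\ge0$. Therefore:

- if two of the $w_j$ agree at a point, their value is at least $1/2$;
- if three agree, their value is at least $w_*:=1/\sqrt3$.

In particular, on the geodesic containing an edge, $w_j=a\cosh s$ for a suitable arclength $s$, with $a\ge1/2$. So edges have bounded length, and $w\ge w_*$ at their endpoints.

**Step 2: a vector field.** Define $\psi(w)=\kappa-\frac12\operatorname{artanh}w$ for $w\le w_*$. By (6), $\psi(w_*)<0$. Extend $\psi$ linearly so that $\psi(3/4)=0$, and by zero after that. Set
$$Z=\psi(w)\nabla\log w .$$
This is a bounded vector field. Inside a cell, with $q=|\nabla\log w|^2\in[0,1]$,
$$\operatorname{div}Z=(1-q)\,2\psi+q\,(w\psi)'.$$

For $w<w_*$, we have $(w\psi)'=\kappa-v(\tau)$ and $2\psi=2\kappa-\tau\ge\kappa-v(\tau)$. For $w>w_*$, both $2\psi$ and $(w\psi)'$ are at least $2\psi(w_*)$, which is at least $\kappa-v(\tau)$. So the absolutely continuous part of $\operatorname{div}Z$ is at least $\kappa-v(\tau)$ almost everywhere.

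**Step 3: the edges.** On an edge $e$ between cells $i$ and $j$, the singular part of $\operatorname{div}Z$ is $-c_e\,\psi(w)\,ds/w$. Here $c_e=|\nabla(w_i-w_j)|$ is constant along $e$, because $w_i-w_j$ is a linear function vanishing there. We claim that
$$\int_e\psi(w)\,\frac{ds}w\le0 .\tag{7}$$

Since $\psi\le0$ where $w\ge w_*$, it suffices to treat the part of $e$ where $w<w_*$. If this part is nonempty, it is the whole interval $\{a\cosh s<w_*\}$. Write $\cos\varphi=\sqrt3a$, so that $\varphi\le\pi/6$. The substitution $\cosh s=1/\cos(\lambda\varphi)$ turns the integral over this interval into
$$\frac{2\varphi}a\int_0^1\Big(\kappa-\tfrac12\operatorname{artanh}\frac{\cos\varphi}{\sqrt3\cos\lambda\varphi}\Big)d\lambda .$$
The ratio $\cos\varphi/\cos\lambda\varphi$ is nonincreasing in $\varphi$, and the integral vanishes at $\varphi=\pi/6$ by (6). This proves (7).

**Step 4: averaging.** The field $\mathbb EZ$ is invariant under $\operatorname{Aut}\mathbb D$, so it vanishes. Hence $\mathbb E\operatorname{div}Z=0$ as a measure.

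Move the singular mass of each edge to its midpoint. By the mass transport principle in $\mathbb H^2$ [BS], applied separately to the positive and negative parts, this does not change the expected mass per unit area. By (7), the resulting measure is nonnegative. So the absolutely continuous part has nonpositive expectation, and $\mathbb E(\kappa-v(\tau))\le0$. ∎

Now let $M$ be a filling of a connected surface $Y$. A unit tangent vector $\xi$ of $Y$, lifted to $\Omega$, determines a covering map $f_\xi$ from $\mathbb D$ to a component of $\Omega$. Postcompose with a Möbius map so that $f_\xi(\zeta)=\zeta+O(\zeta^3)$. Let $\Lambda_\xi$ be the resulting normalized limit set. We choose $\xi$ at random according to Liouville measure.

**Proposition 6.** Let $M_n$ be fillings of a sparse sequence $Y_n$, with $\int k\,dA=o(A_n)$. Along a subsequence, $\Lambda_\xi$ converges in law to a random set $\Lambda$, and
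$$\liminf V_R(M_n)/A_n\ge\kappa(1-p),\qquad p=\mathbb P(\Lambda=\partial\mathbb D).$$

*Proof.* The expected integral of $k\circ f_\xi$ over any fixed hyperbolic disc tends to zero. So the Schwarzian of $f_\xi$ tends to zero, and $f_\xi\to\mathrm{id}$, locally uniformly in probability. In particular, $\Lambda_\xi\in\mathcal K_{1/2}$ with probability tending to 1.

Pass to a subsequence that converges in law. By Skorokhod's theorem, we may assume the convergence is almost sure. By the kernel theorem, $\mathbb D$ is a component of the complement of the limit $\Lambda$.

The right action of $h\in\operatorname{Aut}\mathbb D$ on unit tangent vectors preserves Liouville measure. We have $f_{\xi h}=\gamma\circ f_\xi\circ h$ and $\Lambda_{\xi h}=\gamma\Lambda_\xi$ for a Möbius map $\gamma$, which tends to $h^{-1}$ in probability. So the law of $\Lambda$ is invariant.

Next we show that all components are round. Define
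$$I_r(z)=\int_{\{\zeta\in\Omega\,:\,d(E_0z,E_0\zeta)<r\}}k(\zeta)\,dA(\zeta).$$
If $d(E_0z,x)<r$, then $\rho(z)=\nu_{E_0z}(z)\le e^r\nu_x(z)$. So for fixed $x$, the set of such $z$ has hyperbolic area at most $4\pi e^{2r}$. Fubini's theorem on $(\Omega\times\Omega)/\Gamma$ gives
$$\int_{Y_n}I_r\,dA\le4\pi e^{2r}\int_{Y_n}k\,dA=o(A_n).$$
By Fatou's lemma, the limit almost surely has $I_r(0)=0$ for all $r$. Hence $k\equiv0$ on every component, and every component is a round disc.

By Lemma 1, $G(0)$ converges to $v(\tau(0))$. This includes the case $\tau(0)=\infty$, because
$$G=\tfrac12\tau+\tfrac18(1-4k^2)e^{2\tau}-\tfrac18e^{-2\tau}.$$
By (5) and Fatou's lemma, $\liminf V_R(M_n)/A_n\ge\mathbb E\,v(\tau(0))$. On the invariant event $\Lambda=\partial\mathbb D$ we have $\tau=0$. Apply Lemma 5 conditionally on its complement. ∎

## 5. Partial mirror symmetry

Fix a sufficiently large absolute constant $C_1$. Call a surface $Y$ of genus $g$ *$\theta$-mirrored* if it has a net whose Delaunay cellulation has at most $C_1g$ edges and contains a family $U$ of triangular faces with these properties:

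- $U$ has area at least $\theta A$ and at most $\theta g/100$ boundary sides;
- the surface obtained by gluing the triangles of $U$ along their common sides has a free cellular involution.

**Proposition 7.** In Proposition 6, if $0<\theta<p$, then $Y_n$ is $\theta$-mirrored for all large $n$ in the subsequence.

The involution comes from the Ahlfors–Weill reflection
$$\sigma(z)=\lim_{t\to+\infty}E_t(z)=z+\frac1{(\log\rho)_z}.$$
This map is $\Gamma$-equivariant. Where its value lies in $\Omega$, it descends to a partially defined map of $Y$.

Let $F_r\subset Y$ be the set of points where the injectivity radius exceeds $r$ and the normalized limit set is at spherical Hausdorff distance less than $1/r$ from $\partial\mathbb D$.

**Lemma 8.** For all $r,\epsilon>0$ there is $r'\ge r$, independent of the filling, with the following property. If $x\in F_{r'}$, then $B=B(x,100)$ and $B'=B(\sigma x,100)$ are disjoint embedded discs in $F_r$, and $\sigma$ is defined on both. There is an isometry $\iota:B\to B'$ such that $\sigma$ is within $\epsilon$ of $\iota$ on $B$ and within $\epsilon$ of $\iota^{-1}$ on $B'$.

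*Proof.* Consider any sequence of fillings and points $x_n\in F_{r_n}$ with $r_n\to\infty$, and normalize at $x_n$. Then $\Lambda_n\to\partial\mathbb D$. The uniformizing maps based at $0$ and $\infty$ converge to Möbius maps, and $\sigma\to1/\bar z$ locally uniformly off $\partial\mathbb D$. All the assertions follow for large $n$, provided each compact set $K$ disjoint from $\partial\mathbb D$ eventually injects into the quotient surface.

Suppose instead that $\gamma_nK\cap K\neq\emptyset$ for infinitely many $n$, with $\gamma_n\in\Gamma_n\setminus\{1\}$. The Epstein map $E_0$ is equivariant and uniformly bounded on $K$. So a subsequence of $\gamma_n$ converges to a Möbius map preserving $\partial\mathbb D$. Its square preserves $\mathbb D$, so $\gamma_n^2$ moves $0$ a bounded distance in $\Omega_n$. Since $\Gamma_n$ is torsion-free, $\gamma_n^2\ne1$. This contradicts $\operatorname{inj}(x_n)\to\infty$. ∎

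*Proof of Proposition 7.* We use absolute constants $0<\epsilon\ll\eta\ll1$ and a small number $\alpha>0$. Choose $r_1$ so large that Lemma 8, with $r=100$, applies on $F_{r_1}$, and that
$$\limsup\operatorname{area}(F_{r_1})/A_n\le p+\alpha .$$
Let $r_2$ be given by Lemma 8 with $r=r_1$. Convergence in law and (4) give $\liminf\operatorname{area}(F_{r_2})/A_n\ge p$.

**A symmetric net.** As long as some $x\in F_{r_1}$ is at distance greater than 2 from all points chosen so far, choose $q\in B(x,1/2)$. Add both $q$ and $\sigma(q)$, and call them *partners*.

By Lemma 8, the partner of any chosen point $q$ is within $2\epsilon$ of $\sigma(q)$. So for every $x\in F_{r_1}$, the partner map is within $3\epsilon$ of $\iota$ on $B(x,90)$, and within $3\epsilon$ of $\iota^{-1}$ on $B(\sigma x,90)$.

A new point $q$ is at distance greater than $3/2$ from all earlier points. It follows that $\sigma(q)$ is at distance greater than 1 from them. So the set stays 1-separated, and the process ends.

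We also choose each $q$ in general position. Call four points *$\eta$-cocircular* if they lie within $\eta$ of one circle of radius at most 2. For a 1-separated triple, the set of fourth points with this property has area tending to zero with $\eta$. This is uniform in the triple, by compactness and because three points lie on at most one circle.

Only boundedly many earlier triples lie near $x$. So for a small absolute $\eta$, we can choose $q$ so that it creates no $\eta$-cocircular quadruple. If $6\epsilon<\eta$, its partner then creates no $\eta/2$-cocircular quadruple.

Finally, complete the set to a net by repeatedly adding points at distance greater than 2 from all earlier ones. These unpartnered points lie outside $F_{r_1}$.

The net has at most $Cg$ points of injectivity radius at least $1/2$. By (4), it has at most $C\delta_Y^{-2}n_Y(2)=o(g)$ other points. Euler's formula then gives at most $C_1g$ edges.

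**The family $U$.** Consider a Delaunay face meeting $F_{r_2}$. All net points near it, and near its image under $\sigma$, have partners. By general position the face is a triangle, and all other net points lie more than $\eta/2$ outside its circumcircle.

The circumcircle depends continuously on the triple, uniformly for 1-separated triples on circles of radius at most 2. So if $\epsilon$ is small enough in terms of $\eta$, the three partners also span a Delaunay triangle.

Let $U$ consist of the faces meeting $F_{r_2}$ and their partner triangles. Since the injectivity radius is large there, two of these triangles share a side exactly when they share two vertices. Hence the partner map defines a cellular involution of $U$. It is free because it moves every vertex by more than 100.

For large $n$, the area of $U$ is at least $\operatorname{area}(F_{r_2})\ge\theta A$. A face outside $U$ and adjacent to it lies in $F_{r_1}\setminus F_{r_2}$. Such a face has boundedly many sides and area bounded below. So $U$ has at most $C(\alpha+o(1))A$ boundary sides. Take $\alpha$ small in terms of $\theta$. ∎

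## 6. Mirrored surfaces are rare

For a compact surface $S$, possibly disconnected or nonorientable, define the *Euler genus*
$$e(S)=2\,\#\pi_0(S)-\chi(S)-\#\pi_0(\partial S).$$

**Lemma 9.** Up to isomorphism, at most $C^NN^e$ surfaces of Euler genus $e$ can be glued from polygons having at most $N$ sides in total.

*Proof.* Use the tree–cotree decomposition of the dual ribbon graph. First glue the polygons along a spanning tree in each component. This is encoded by a plane forest, so there are at most $C^N$ choices.

Next choose $e$ further gluings, after which each component of the ribbon graph has one boundary circle and its full Euler genus. There are at most $C^NN^e$ choices, including twists.

The remaining gluings are untwisted and noncrossing along these boundary circles. They are encoded by a word in parentheses and blanks, so there are at most $C^N$ choices. ∎

**Lemma 10.** For fixed $\theta>0$ and large $g$, at most $C^gg^{(2-\theta/2)g}$ cellulations occur in the definition of a $\theta$-mirrored surface of genus $g$.

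*Proof.* Let $\bar U$ be the quotient of $U$ by the involution. Let $U'$ be the surface glued from the remaining faces, and let $b\le\theta g/100$ be the number of boundary sides of $U$.

Gauss–Bonnet gives $-\chi(U)\ge2\theta(g-1)-b/2$, so
$$e(U)\ge2\theta(g-1)-3b/2 .$$
The surface $U$ has at most $b+1$ components. The surface $\bar U$ has half its Euler characteristic and at least half as many boundary circles. Hence $e(\bar U)\le e(U)/2+b+1$. Also $e(U)+e(U')\le2g$. For large $g$, it follows that
$$e(U')+e(\bar U)+b\le2g-\theta(g-1)+3b+1\le(2-\theta/2)g .$$

The cellulation is determined by $U'$, by $\bar U$, by a double cover of $\bar U$, and by the gluing of the $b$ boundary sides. With $N=2C_1g$, there are at most $2^N$ double covers and $(2N)^b$ gluings. Apply Lemma 9 and sum over the possible values of $e(U')$, $e(\bar U)$ and $b$. ∎

**Lemma 11.** A Teichmüller ball of radius $r$ in genus $g$ has Weil–Petersson volume at most $e^{C(1+r)g}$.

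*Proof.* Put $d=6g-6$. The Bers embedding, based at any point, realizes Teichmüller space as a domain between the balls of radii $1/2$ and $3/2$ in a normed space of real dimension $d$. By Royden's theorem, the Teichmüller metric is the Kobayashi metric. So there is an absolute $r_0$ such that every ball of radius $2r_0$ is $C$-bi-Lipschitz to a subset of the unit ball of such a normed space.

Such a ball is covered by $(C/s)^d$ balls of radius $s$, for any $s\le r_0$. Teichmüller space is geodesic, so by iteration a ball of radius $r$ is covered by $(e^{C(1+r)}/s)^d$ balls of radius $s$.

By Cauchy–Schwarz, $d_{WP}\le C\sqrt g\,d_T$. Let $\omega_d\le(C/d)^{d/2}$ be the volume of the Euclidean unit ball. Letting $s\to0$ bounds the Weil–Petersson volume by $\omega_d\big(C\sqrt g\,e^{C(1+r)}\big)^d$. ∎

**Proof of Theorem A.** We use three known facts.

- The Weil–Petersson volume of $\mathcal M_g$ is at least $C^{-g}g^{2g}$ [ST].
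- For fixed $L$, the variable $n_X(L)$ converges in law to a Poisson variable with mean $\int_0^L(\cosh t-1)\,dt/t$ [MP].
- Moving a Teichmüller distance $T$ changes geodesic lengths by a factor of at most $e^{2T}$ (Wolpert's inequality).

Assume $\varepsilon<1$ and put $\theta=\varepsilon/(2v_8)$. Choose $R_g\to\infty$ so slowly that $R_g\le\log g$ and $D(R_g^{-2})\le\sqrt{\log g}$ for large $g$, and that the set
$$\mathcal A_g=\{X:\operatorname{sys}X\ge1/R_g,\ \ n_X(R_g)\le\sqrt g\}$$
has probability tending to 1.

Put $T_g=\frac14\log R_g$. A surface $Y$ within distance $T_g$ of $\mathcal A_g$ has $\operatorname{sys}Y\ge R_g^{-2}$ and $n_Y(\sqrt{R_g})\le\sqrt g$. So every sequence of such surfaces is sparse. By (5), for large $g$ all their fillings have $V_R\ge-(D(1)+1)A$.

Let $\mathcal B_g\subset\mathcal A_g$ be the set of surfaces having a filling with $V_R\le(v_8-\varepsilon)g$. We claim that for large $g$, every $X\in\mathcal B_g$ is within distance $T_g$ of a $\theta$-mirrored surface.

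If not, take a sequence of counterexamples. Lemma 4 moves each by at most $T_g$ to a surface with a filling satisfying $V_R\le(v_8-\varepsilon)g$ and $\int k\,dA=o(A)$. Proposition 6 gives $p\ge\varepsilon/v_8>\theta$. Proposition 7 then gives a contradiction.

By Lemmas 3 and 10, $\mathcal B_g$ is covered by $C^gg^{(2-\theta/2)g}$ Teichmüller balls of radius $T_g+D(R_g^{-2})=o(\log g)$. By Lemma 11, its volume is at most $g^{(2-\theta/2+o(1))g}$. So its probability tends to zero. ∎

## 7. Handlebodies need not minimize

In this section $X$ may be disconnected, with all components of genus at least 2. Let $s(X)$ be the infimum of $V_R$ over Schottky fillings of $X$. It is finite by Koebe's retrosection theorem and Proposition 2.

**Lemma 12.** Suppose $X$ is disconnected and has a filling with $V_R\le s(X)-a$. Then two components of $X$ can be joined by a neck so that the resulting surface $X^\sharp$ has a filling with $V_R\le s(X^\sharp)-a+C$.

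*Proof.* **Locality of $W$.** Consider a path of boundary metrics that changes only on a bounded number of embedded coordinate discs. Suppose that on slightly larger discs the metrics are uniformly comparable to the Euclidean metric, with uniformly bounded derivatives in space and time. Then $W$ changes by a bounded amount, independently of the filling.

To see this, apply (E4). The terms $\delta K$ and $\mu$ are bounded and supported in the discs. Isothermal coordinates exist on discs of uniform size, with controlled conformal factors. The projective chart is univalent on each such disc, so its Schwarzian is bounded by the Kraus–Nehari inequality. The cocycle property of the Osgood–Stowe differential then bounds $Q(h)$.

**The surface.** In two components of $X$, choose points $p_1,p_2$ of injectivity radius at least $1/2$. Rescale Poincaré coordinates at these points to get embedded discs $\{|w_i|<R\}$, where $R$ is a large absolute constant.

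Fix a conformal metric $h$ on $X$ that is given on $\{|w_i|\le10\}$ by one universal rotationally symmetric formula, equal to $|dw|/|w|$ for $|w|\ge1/2$. Remove the discs $\{|w_i|<1\}$ and insert a flat cylinder of length $\ell$. Call the result $(X_\ell,h_\ell)$.

**The fillings.** Let $M$ be a filling of $X$. Attaching a 1-handle and uniformizing gives a filling $M^\sharp$ of $X_\ell$. We claim that, with an absolute error bound,
$$W(M^\sharp,h_\ell)=W(M,h)-\pi\ell/2+O(1).\tag{8}$$

Take projective coordinates $z_i=w_i+O(w_i^3)$ for $M$. They are univalent on $\{|w_i|<R\}$, so on $\{|w_i|\le10\}$ they are uniformly close to $w_i$. Using fixed cutoffs, construct:

- a diffeomorphism $\Psi$ of $X$, supported in the discs $\{|w_i|<4\}$, with $w_i\circ\Psi=z_i$ on $\{|w_i|\le3\}$;
- a conformal metric $h'$, equal to $\Psi^*h$ on $\{|w_i|\le3\}$ and to $h$ outside the discs $\{|w_i|<4\}$.

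By locality, $W(M,h')=W(M,h)+O(1)$.

The half-spaces over the discs $\{|z_i|<1\}$ embed disjointly in $M$. Remove them and insert the slab between two concentric hemispheres at distance $\ell$. This gives a convex co-compact manifold $M_\ell$, whose boundary metric $h'_\ell$ is obtained from $h'$ by inserting the flat cylinder.

For large $S$, the region $N_S$ loses two caps that do not depend on $M$. It gains a solid cylinder of length $\ell$ and some radius $r$. The cylinder contributes
$$\pi\ell\sinh^2r-\tfrac\pi2\ell\cosh2r=-\pi\ell/2$$
to $\operatorname{vol}-\frac12\int H$. So $W(M_\ell,h'_\ell)-W(M,h')+\pi\ell/2$ is an absolute constant.

Finally, $\Psi$ carries $h'_\ell$ to a metric on $X_\ell$ that differs from $h_\ell$ only on the annuli $\{2\le|w_i|\le4\}$. Applying locality to the linear path between these two metrics proves (8).

**Comparison.** By (8) and (E3),
$$V_R(M^\sharp)=V_R(M)+P(\ell)+O(1),\tag{9}$$
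where $P(\ell)$ is independent of $M$.

As $\ell\to\infty$, the surface $X_\ell$ converges to a surface with one node. Its hyperbolic metric $e^{2u}h_\ell$ converges on compact sets away from the node [Wo]. All primitive geodesics other than the neck have length at least some $\delta>0$ independent of $\ell$.

In particular, $u$ is bounded on the support of the curvature of $h_\ell$. It is bounded above everywhere, by the Schwarz lemma. So (E3) bounds $V_R(M^\sharp)-W(M^\sharp,h_\ell)$ from above, independently of $\ell$. Hence $P(\ell)\to-\infty$.

Now consider any Schottky filling of $X_\ell$. If the neck is compressible, it bounds a separating disc, which splits the handlebody into two handlebodies. By Ahlfors–Bers uniqueness, the filling is then $M^\sharp$ for a Schottky filling $M$ of $X$. By (9), it has $V_R\ge s(X)+P(\ell)-C$.

If the neck is not compressible, none of its powers is trivial in the filling. Then $\Omega$ has injectivity radius at least $\delta/2$, and Proposition 2 gives $V_R\ge-D(\delta)A$. This exceeds $s(X)+P(\ell)$ for large $\ell$.

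Thus $s(X_\ell)\ge s(X)+P(\ell)-C$ for large $\ell$. Applying (9) to the given filling completes the proof. ∎

**Proof of Theorem B.** Write $g=2n$ or $g=2n+3$. By Theorem A, for large $n$ there is a surface $X$ of genus $n$ with $s(X)\ge(v_8-\varepsilon/2)n$. The surface $X\sqcup\bar X$ has a Fuchsian filling with $V_R=0$, whereas $s(X\sqcup\bar X)=2s(X)$.

If $g$ is odd, add a component of genus 3, with a Schottky filling whose renormalized volume is within 1 of the infimum. Apply Lemma 12 once or twice. This gives a connected surface of genus $g$ with a gap of at least $2s(X)-C$, which exceeds $(v_8-\varepsilon)g$ for large $g$. ∎

## 8. The dimension of the limit set

**Proof of Theorem C.** By Sullivan's theorem [Su], if $\dim\Lambda\le1$ then the bottom of the spectrum of $M$ equals 1. It therefore suffices to find $f\in H^1(M)$ with $\int(|\nabla f|^2-f^2)<0$.

For small $\beta>0$, take $f=F\circ m$, where $F(t)=1$ for $t\ge0$ and $F(t)=e^{\beta t}/\cosh t$ for $t\le0$. By (3) and $|\nabla m|\le1$, we have $f\in H^1(M)$ and
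$$\int_M(|\nabla f|^2-f^2)\le\int_X\int_{-\infty}^\tau(F'^2-F^2)J\,dt\,dA .$$

For $t<0$,
$$(F'^2-F^2)\cosh^2t=\beta^2e^{2\beta t}-(e^{2\beta t}\tanh t)' .$$
Put $a=\min(\tau,0)$. As $\beta\to0$, the inner integral over $(-\infty,a]$ converges, uniformly on $X$, to
$$-\tanh a+k^2\int_{-\infty}^a\frac{e^{2t}}{\cosh^4t}\,dt\ \le\ -v(a)+\tfrac12e^{2a}k^2=-\Phi(a).$$
Here $\Phi$ is the primitive of $J$ from the proof of Proposition 2.

The integral over $[a,\tau]$ equals $\Phi(a)-\Phi(\tau)$. Adding the two contributions and applying Proposition 2 gives
$$\limsup_{\beta\to0}\int_M(|\nabla f|^2-f^2)\le-V_R(M)<0 .\qquad∎$$
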